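# The sharp constant in Hofer's cylinder embedding problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $2\le k<n$. We prove that the symplectic cylinder of radius $1$ in $\mathbb R^{2n}$ embeds into the product of a $2k$-dimensional ball with $\mathbb R^{2(n-k)}$ if and only if the ball has radius at least $\sqrt{k+1}$. The case $k=2$ is due to Guth, Hind–Kerman and Pelayo–Vũ Ngọc. We also find the sharp constants for polydisc targets, which do not depend on the dimension.

## 1. Introduction

We measure sizes by area. Put
$$B^{2k}(R)=\{z\in\mathbb C^k:\pi|z|^2<R\},\qquad D(R)=B^2(R),\qquad Z^{2n}=D(1)\times\mathbb C^{n-1}.$$
Hofer [Ho] asked whether $Z^{2n}$ embeds symplectically into $B^{2n-2}(R)\times\mathbb C$ for some $R$. More generally, one asks for which $R$ there is a symplectic embedding
$$Z^{2n}\hookrightarrow B^{2k}(R)\times\mathbb C^{n-k},\qquad 2\le k<n.\tag{$*$}$$

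### Previous results

* **The case $k=2$.** Guth [Gu] embedded all bounded parts of the cylinder with a uniform $R$. Hind and Kerman [HK] showed that the threshold is $3$. Pelayo and Vũ Ngọc [PV2] embedded the whole cylinder at $R=3$. For the target $D(R_1)\times D(R_2)\times\mathbb C^{n-2}$ the sharp condition is $\min R_i\ge2$ [HK, PV1]. Later work, notably by Hind [Hi] and McDuff–Siegel [MS2], replaces the cylinder by a stabilized ellipsoid. The bounded factor of the target there is still four-dimensional.

* **Constructions for $k\ge3$.** The best published result I know is that $(*)$ exists for $R\ge 3\cdot2^{k-1}-2$ [PV1]. It comes from iterating the case $k=2$. Iterating along a balanced binary tree lowers the bound to order $k^2$.

* **Obstructions for $k\ge3$.** The $k$-th Ekeland–Hofer capacity [EH] gives $R\ge k$. Stabilized embeddings of higher-dimensional ellipsoids are studied by means of tangency constraints in [St].

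### Results

**Theorem A.** *Let $2\le k<n$. An embedding $(*)$ exists if and only if $R\ge k+1$. In particular, the optimal constant in Hofer's question is $R=n$, and it is attained.*

**Theorem B.** *Let $k=k_1+\dots+k_l<n$, and assume that $l\ge3$ or that some $k_i\ge3$. Then $Z^{2n}$ embeds symplectically into*
$$B^{2k_1}(R_1)\times\dots\times B^{2k_l}(R_l)\times\mathbb C^{n-k}$$
*if and only if $R_i\ge k_i+1$ for all $i$. In particular, $Z^{2n}$ embeds into $D(2)^{n-1}\times\mathbb C$.*

Both theorems rest on one construction. Let $k\ge3$ and $m=k-1$. Number the coordinates of $\mathbb C^k$ as $z_0,\dots,z_m$, and put $p_j=\pi|z_j|^2$. Define
$$X=B^6(4)\cap D(2)^3,\qquad M=\big(X\times D(1)^{k-3}\big)\cup\bigcup_{i<j}\{p_i+p_j<2,\ p_l<1\text{ for }l\ne i,j\}.$$
Note that $M\subset B^{2k}(k+1)\cap D(2)^k$.

**Theorem C.** *For every $k\ge3$ there is a symplectic embedding $Z^{2k+2}\hookrightarrow M\times\mathbb C$.*

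Theorem C is the main new result. The matching obstruction follows the strategy of [HK] and [MS1]. It may overlap with [St], and I claim no priority for it. Section 7 gives a proof.

### Method

We immerse a large part of $T^*\mathbb T^m\times D(1)$ into $M$, injectively on the common level sets of two commuting functions. One extra factor $\mathbb C$ then separates the level sets. This extends a trick of Polterovich and Guth [Gu].

To build the immersion, we slice the momentum space $\mathbb R^m$ by a generic pencil of hyperplanes. If a hyperplane contains no nonzero integer vector, its slice can be made arbitrarily small by an element of $GL_m(\mathbb Z)$, and then it fits into $M$. Different choices of this element are compared using versions of Chekanov's equivalences of product tori [Ch]. The remaining hyperplanes are crossed in a neighbourhood of an elliptic curve.

## 2. A model embedding and three moves

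Sections 2–6 prove Theorem C.

**Conventions.** A map *on* a closed set means a map defined near it, and identities between such maps are identities of germs. Two symplectic embeddings $f,g$ of a compact set into $M$ are *equivalent*, written $f\sim g$, if $g=\psi\circ f$ for a symplectomorphism $\psi$ of $M$.

An isotopy $f_r$ of symplectic embeddings is *exact* if the 1-forms $\omega(\partial_rf_r,df_r(\cdot))$ are exact. This holds if $f_r^*\lambda$ changes by exact forms for some primitive $\lambda$ of $\omega$. Exactness is preserved under composition with a fixed symplectic immersion. The ends of an exact isotopy of embeddings are equivalent, as one sees by cutting off the Hamiltonian.

Let $\mathbb T=\mathbb R/\mathbb Z$ and $e(\phi)=e^{2\pi i\phi}$. Write $z_j=\sqrt{p_j/\pi}\,e(\phi_j)$, so that $\omega=\sum dp_j\wedge d\phi_j$. Put
$$Y=\mathbb R^m\times\mathbb T^m\times(0,1)^2\ni(u,\theta,s,\vartheta),\qquad \omega=\sum du_j\wedge d\theta_j+ds\wedge d\vartheta .$$
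A matrix $A\in GL_m(\mathbb Z)$ acts symplectically by $\hat A(u,\theta,s,\vartheta)=(Au,A^{-T}\theta,s,\vartheta)$. The formulas
$$p_0=s,\quad \phi_0=\vartheta-\theta_1-\dots-\theta_m,\qquad p_j=s+u_j,\quad\phi_j=\theta_j\quad(1\le j\le m)\tag{1}$$
define a symplectic embedding $\iota$ of $\{0<s+u_j<1\text{ for all }j\}$ into $D(1)^k\subset M$.

We shall use a factorization of $\iota$. Define a symplectic embedding $\kappa:(0,\infty)\times\mathbb T\times\mathbb C^2\to\mathbb C^3$ by
$$\kappa(u_1,\theta_1,w_0,w_2)=\Big(e(-\theta_1)w_0,\ \sqrt{u_1/\pi+|w_0|^2}\;e(\theta_1),\ w_2\Big).$$
Define also
$$\iota'(u,\theta,s,\vartheta)=\Big(u_1,\ \theta_1,\ \sqrt{s/\pi}\,e(\vartheta-\theta_2-\dots-\theta_m),\ z_2,\dots,z_m\Big),$$
with $z_2,\dots,z_m$ as in (1). This is a symplectic embedding, and it is defined with no restriction on $u_1$. Where $u_1>0$ we have $\iota=(\kappa\times\mathrm{id})\circ\iota'$.

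Until Section 6 we fix $\tau\in(0,\frac12)$. Put $\delta=\tau/50$, and for $K\subset\mathbb R^m$ put
$$Y(K)=Y_\tau(K)=K\times\mathbb T^m\times[\tau,1-\tau]^2 .$$
Define $S,E\in GL_m(\mathbb Z)$ by
$$Su=(u_1-u_2,\,-u_2,\,u_3-u_2,\dots,u_m-u_2),\qquad Eu=(u_1+u_2,\,u_2,\dots,u_m).$$

**Lemma 2.1.** *Let $K\subset(-\delta,\delta)^m$ be compact. Then $\iota\hat A\sim\iota$ on $Y(K)$ in each of these cases:*

(a) *$A$ is a permutation matrix;*

(b) *$A=S$;*

(c) *$A=E$, and $u_1>0$ on $K$.*

*Proof.* The transposition of $z_i$ and $z_j$ is the end of a path in $U(2)$ that keeps $D(1)^k$ inside $M$. This proves (a).

Let $\chi_r$ be the Hamiltonian flow $s\mapsto s+ru_2$, $\theta_2\mapsto\theta_2-r\vartheta$. By (1), $\iota$ followed by the transposition of $z_0$ and $z_2$ equals $\iota\hat S\chi_1$. The maps $\iota\hat S\chi_r$, $0\le r\le1$, are all defined on $Y(K)$. This proves (b), even for $K\subset(-2\delta,2\delta)^m$.

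For (c), let $S'u=(u_1,-u_2,u_3-u_2,\dots,u_m-u_2)$. Then $\iota'$ followed by the transposition of $w_0$ and $w_2$ equals $\iota'\hat S'\chi_1$. Join this transposition to the identity in $U(2)$, and compose with $\kappa\times\mathrm{id}$. Along the resulting isotopy, $p_0+p_2<2-\tau$ and $p_1=u_1+p_0<2$, so the image stays in $M$. Hence
$$\iota\sim\iota\hat S'\chi_1\sim\iota\hat S'.$$
Now apply (b) to $S'K$, and use $SS'=E$. ∎

## 3. Using an elliptic curve

Let $B$ be the closure of $B^4(2-\tau)$, with coordinates $w=(w_0,w_2)$. Put
$$B_*=\{w\in B:\pi|w_0|^2\ge\tau/2,\ \pi|w_2|^2\ge\tau/2\}.$$

**Lemma 3.1.** *Let $I\subset(0,\tau/4)$ be a compact interval. There exist:*

* *a compact symplectic surface $\Sigma$ with boundary, whose interior contains $I\times\mathbb T$ as a nonseparating annulus;*
* *a symplectic embedding $j:\Sigma\times B\to X$ that equals $\kappa$ on $I\times\mathbb T\times B_*$.*

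*Proof.* For a strictly plurisubharmonic function $\varphi$, write $\omega_\varphi=\frac{i}{2\pi}\partial\bar\partial\varphi$. Give $\mathbb C^3\times\mathbb C^2$ the Kähler form with potential
$$\tfrac\tau4\log(1+|z|^2)+2b\log(1+|w|^2),\qquad b=1-\tau/3.$$
The second factor is equivariantly symplectomorphic to $B^4(2b)$, so we regard $B$ as a subset of it. The punctured $z_1$-axis is $(0,\tau/4)\times\mathbb T$, so we regard $I\times\mathbb T$ as a subset of that axis.

*Step 1: a family of threefolds.* For real $\sigma,\eta$ put
$$f_\sigma(z)=\big(z_0z_1-\sigma-\sigma z_2(z_0+z_1),\ \ z_2-\sigma z_0z_1\big),$$
$$C_\sigma=f_\sigma^{-1}(0),\qquad X_{\sigma,\eta}=\{(z,w):f_\sigma(z)=\eta w\}.$$
On the locus where $\eta\ne0$ or $df_\sigma$ has rank two, the $X_{\sigma,\eta}$ form a smooth family of Kähler manifolds. Symplectic parallel transport in this family is exact, and it is defined for a short time on every compact set.

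We have $X_{\sigma,0}=C_\sigma\times\mathbb C^2$. The set $I\times\mathbb T\times B\subset X_{0,0}$ lies in the smooth locus. Transport it first in the $\sigma$-direction and then in the $\eta$-direction. For small $\sigma_0>0$ this gives a smooth family of embeddings
$$e_{\sigma,\eta}:I\times\mathbb T\times B\to X_{\sigma,\eta},\qquad 0\le\sigma,\eta\le\sigma_0 .$$
Each $e_{\sigma,0}$ is the product of an embedding $I\times\mathbb T\to C_\sigma$ with the identity of $B$.

Eliminating $z_2$ identifies $C_\sigma$ with the plane cubic
$$P_\sigma:=z_0z_1\big(1-\sigma^2(z_0+z_1)\big)-\sigma=0.$$
Its projective closure is smooth for $0<\sigma^5<1/27$, and $dz_1/\partial_{z_0}P_\sigma$ is a holomorphic form on that closure. As $\sigma\to0$, the period of this form along the core of our annulus tends to $\oint dz_1/z_1\neq0$. So, for small $\sigma_0$, the annulus is nonseparating in $C_{\sigma_0}$.

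Choose a compact subsurface $\Sigma\subset C_{\sigma_0}$ in which it is still nonseparating. Fix $\eta\in(0,\sigma_0]$ so small that all of $\Sigma\times B$ can be transported to $X_{\sigma_0,\eta}$. Then $e_{\sigma_0,\eta}$ extends to a symplectic embedding of $\Sigma\times B$.

*Step 2: mapping into $X$.* Projection to $z$ identifies $X_{\sigma,\eta}$ with $(\mathbb C^3,\omega_{\varphi_\sigma})$, where
$$\varphi_\sigma=\tfrac\tau4\log(1+|z|^2)+2b\log(1+|f_\sigma|^2/\eta^2).$$
Let $\varphi_X=\log\sum_\nu|z^\nu|^2$, summed over all $\nu\in\{0,1,2\}^3$ with $|\nu|\le4$. Its moment map is $\sum\nu|z^\nu|^2/\sum|z^\nu|^2$, which takes values in $\{p_i<2,\ \sum p_i<4\}$. Thus action-angle coordinates embed $(\mathbb C^3,\omega_{\varphi_X})$ equivariantly into $X$.

The components of $f_\sigma$ have degree at most two, and degree at most one in each variable. Therefore
$$\varphi_\sigma\le(b+\tau/4)\varphi_X+O(1),\qquad\text{where } b+\tau/4<1 .$$
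We now glue potentials, in the manner of [WN]. Let $\tilde\varphi_\sigma$ be the regularized maximum [De, I.5.18] of $\varphi_\sigma$ and $\varphi_X-C$. It is strictly plurisubharmonic, and it equals $\varphi_X-C$ outside a compact set. For large $C$ it equals $\varphi_\sigma$ on a ball about $0$ that contains all the images constructed in Step 1.

Moser's argument along the segment from $\tilde\varphi_\sigma$ to $\varphi_X-C$ gives symplectic embeddings
$$h_\sigma:(\mathbb C^3,\omega_{\tilde\varphi_\sigma})\to X .$$
They depend smoothly on $\sigma$, and $h_0$ is $\mathbb T^3$-equivariant. The isotopy $h_\sigma e_{\sigma,\eta}$ is exact, since parallel transport is exact and $\mathbb C^3$ is simply connected. Its end at $\sigma_0$ extends to $\Sigma\times B$. Hence so does $h_0e_{0,\eta}$.

*Step 3: comparison with $\kappa$.* Let $\mathbb T^3$ act on $z$ in the standard way, and on $w$ by $(t_0t_1w_0,t_2w_2)$. This action preserves each $X_{0,\eta}$, so transport at $\sigma=0$ is equivariant and preserves the moment map. The same holds for $h_0$, with all moment maps normalized to vanish at the origin.

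On $I\times\mathbb T\times B$ the moment map is $(\pi|w_0|^2,\ u_1+\pi|w_0|^2,\ \pi|w_2|^2)$. So $h_0e_{0,\eta}$ and $\kappa$ are equivariant embeddings with the same moment map. Near $I\times\mathbb T\times B_*$ the action is free and the moment image is convex. There the two embeddings differ by a map $(p,\phi)\mapsto(p,\phi+\nabla G(p))$. Composing with the flow of a cut-off of $G$ removes this difference. ∎

The next lemma lets $u_1$ be arbitrarily large. The map $\Xi_r$ in its proof is modelled on Guth's device for avoiding a puncture [Gu].

**Lemma 3.2.** *Let $K\subset\mathbb R\times(-\delta,\delta)^{m-1}$ be compact. Let $K_\pm\subset K$ be compact sets and $N_\pm$ integers such that*
$$0<u_1-N_\pm u_2<\delta\quad\text{on }K_\pm.$$
*Then there is a symplectic immersion $\Phi:Y(K)\to M$ with these properties:*

(i) *if $\Phi(q)=\Phi(q')$ and $|u_1(q)-u_1(q')|<\delta$, then $q=q'$;*

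(ii) *$\Phi\sim\iota\hat E^{-N_\pm}$ on $Y(K_\pm)$.*

*Proof.* Choose $c\in(0,\delta)$ with $u_1-N_\pm u_2>c$ on $K_\pm$. Apply Lemma 3.1 with $I=[c/2,10\delta]$.

*Step 1: unrolling the handle.* In $\Sigma$, join the two ends $\partial I\times[0,\frac12]$ by a band in the complement of $I\times\mathbb T$. The band and $I\times[0,\frac12]$ form a second annulus. Extend $\theta_1$ to it as a circle fibration over $[0,\frac12]$. The Hamiltonian flow of $\theta_1$ extends the inclusion of the first annulus to a symplectic immersion
$$\varpi:\mathcal C\to\Sigma,\qquad \mathcal C=(\operatorname{int}I\times\mathbb T)\cup(\mathbb R\times(0,\tfrac12)).$$
Composing with $j$ gives a symplectic immersion
$$H:\mathcal C\times B\times D(1)^{k-3}\to M.$$
Each orbit of the flow has period greater than $|I|>9\delta$. Therefore:

> (†) Two distinct points with the same image under $H$ differ only in the first coordinate, and by more than $9\delta$.

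Put $\tilde\iota=H\circ\iota'$. It agrees with $\iota$ at the points under consideration with $u_1\in\operatorname{int}I$.

*Step 2: the immersion.* Choose a smooth $g_0:\mathbb R\to\mathbb R$ with
$$g_0(0)=0,\qquad g_0(\theta+1)=g_0(\theta)+1,\qquad 0\le g_0'\le3,\qquad \operatorname{supp}g_0'\subset(0,\tfrac12)+\mathbb Z.$$
Put $g_r=(1-r)g_0+r\,\mathrm{id}$. Then $g_r'\le3$ everywhere, and $g_r'=r$ outside $(0,\frac12)+\mathbb Z$. For $0<r\le1$ define
$$\Xi_r(u_1,\theta_1)=\big(c+g_r'(\theta)(u_1-c),\ \theta\big),\qquad\theta=g_r^{-1}(\theta_1),$$
leaving the other coordinates unchanged. This map preserves $(u_1-c)\,d\theta_1$, and $\Xi_1=\mathrm{id}$.

Choose $\varepsilon\in(0,1)$ with $\varepsilon|u_1-c|<c/2$ on $K$ and $\varepsilon|N_\pm|\delta<c/2$. Then $\Xi_\varepsilon$ sends the $(u_1,\theta_1)$-coordinates of $Y(K)$ into $\mathcal C$. Set
$$\Phi=\tilde\iota\circ\Xi_\varepsilon.$$
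Property (i) follows from (†) and $g_\varepsilon'\le3$.

*Step 3: proof of (ii).* Fix a sign, and put $N=N_\pm$ and $K'=E^{-N}K_\pm$. On $K'$ we have $c<u_1<\delta$. We must show that $\Phi\hat E^N\sim\iota$ on $Y(K')$.

For $0\le r\le1$ define
$$\Theta_r:\quad u_1\mapsto u_1+Ng_r'(\theta_1)u_2,\qquad\theta_2\mapsto\theta_2-Ng_r(\theta_1).$$
These maps preserve $\sum u_j\,d\theta_j$, and direct substitution gives $\Xi_\varepsilon\hat E^N=\Theta_\varepsilon\Xi_\varepsilon$. Consider on $Y(K')$ the maps
$$\tilde\iota\,\Theta_{r'}\,\Xi_r,\qquad 0\le r'\le\varepsilon\le r\le1.$$
If the new angle $\theta$ lies outside $(0,\frac12)$, the new first coordinate is $c+r(u_1-c)+Nr'u_2\in(c/2,2\delta)$. So these maps are defined. They are injective by (†), because at fixed $(\theta,u_2)$ the first coordinate varies by less than $3\delta$. They form an exact family. Moving $(r',r)$ from $(\varepsilon,\varepsilon)$ to $(0,1)$ gives
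$$\Phi\hat E^N\sim\tilde\iota\,\Theta_0.$$

Let $\lambda_0$ be the $U(2)$-invariant Liouville form on $B$. For a loop $\gamma:\mathbb T\to SU(2)$ that equals the identity outside a compact subset of $(0,\frac12)$, put
$$\Psi_\gamma(u_1,\theta_1,w)=\Big(u_1-(\lambda_0)_{\gamma(\theta_1)w}\big(\gamma'(\theta_1)w\big),\ \theta_1,\ \gamma(\theta_1)w\Big).$$
This is a diffeomorphism of $\mathcal C\times B$ preserving $u_1d\theta_1+\lambda_0$. Extend it by the identity on $D(1)^{k-3}$. By (†), $H\Psi_\gamma\iota'$ is injective on $Y(K')$.

For $\gamma=\operatorname{diag}(e(Ng_0),e(-Ng_0))$, the map $H\Psi_\gamma\iota'$ equals $\tilde\iota\,\Theta_0$, since $u_2=\pi|w_2|^2-\pi|w_0|^2$. For the constant loop it equals $\iota$. As $SU(2)$ is simply connected, these two embeddings are exactly isotopic. ∎

## 4. Short bases of lattices

The norm of a basis means the largest norm of its elements. An *elementary move* is a permutation, a change of sign, or a replacement $\alpha_i\mapsto\alpha_i\pm\alpha_j$ with $j\neq i$.

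**Lemma 4.1.** *Let $\Gamma$ be a free abelian group of rank $r$, with a seminorm on $\Gamma\otimes\mathbb R$. Suppose that $\Gamma$ is generated by elements of norm at most $\varepsilon$.*

(a) *Elements of norm at most $\varepsilon$ that form part of a basis can be completed to a basis of norm at most $r\varepsilon$.*

(b) *Two linearly independent primitive elements $b,b'$ are joined by a sequence of elements in the triangle $\operatorname{conv}(0,b,b')$, in which each consecutive pair is part of a basis.*

(c) *Two bases of norm at most $\varepsilon$ are connected by elementary moves through bases of norm at most $C_r\varepsilon$. The constant $C_r\ge1$ depends only on $r$.*

*Proof.* (a) Extend the given elements to an independent family $v_1,\dots,v_r$ of norm at most $\varepsilon$. Choose a basis $e_1,\dots,e_r$ that begins with the given elements and such that $e_1,\dots,e_i$ generate $\Gamma\cap\operatorname{span}(v_1,\dots,v_i)$ for each $i$. The coefficient of $v_i$ in $e_i$ is the reciprocal of an integer. Subtracting integer multiples of $v_1,\dots,v_{i-1}$ makes the other coefficients at most $1$ in absolute value.

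(b) List the primitive elements of the triangle in angular order. The triangle spanned by $0$ and two consecutive ones contains no further lattice point. Such a pair is therefore a basis of $\Gamma\cap\operatorname{span}(b,b')$.

(c) Use induction on $r$; the case $r=1$ is trivial. If the first elements of the two bases are independent, join them by (b), and complete each consecutive pair by (a). This reduces the problem to two bases of norm at most $r\varepsilon$ that share an element $b$ with $\|b\|\le\varepsilon$.

Give $\Gamma/\mathbb Zb$ the quotient seminorm. The two induced bases are connected through bases of norm at most $rC_{r-1}\varepsilon$. Lift every element that occurs to an element of norm at most $(rC_{r-1}+1)\varepsilon$. Each move then lifts, up to adding a multiple of $b$ to one element. Add this multiple one $\pm b$ at a time. By convexity, all norms stay at most $2(rC_{r-1}+1)\varepsilon$. ∎

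We will apply this to seminorms pulled back from a normed space in which the image of $\Gamma$ is dense. The hypothesis then holds for every $\varepsilon$: subdivide the segment from $0$ to the image of a given element, and approximate the division points by images of elements of $\Gamma$.

### A pencil of hyperplanes

Choose linear coordinates $(x,y,v)\in\mathbb R^{m-2}\times\mathbb R\times\mathbb R$ on the $u$-space $\mathbb R^m$. We require that
$$L=(y,v):\mathbb R^m\to\mathbb R^2$$
send each linearly independent pair in $\mathbb Z^m$ to a linearly independent pair. Almost every choice of coordinates has this property.

Put $\Pi_t=\{v=ty\}$. Then $\Pi_t\cap\mathbb Z^m$ has rank at most one. Call $t$ *resonant* if this group is nonzero. There are only countably many resonant $t$.

From now on $\Gamma=\operatorname{Hom}(\mathbb Z^m,\mathbb Z)$. We identify a basis $(\alpha_1,\dots,\alpha_m)$ of $\Gamma$ with the element $u\mapsto(\alpha_i(u))_i$ of $GL_m(\mathbb Z)$. For $\alpha=\alpha_x\cdot x+\alpha_yy+\alpha_vv$, put
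$$\alpha^t=\alpha_y+t\alpha_v,\qquad\|\alpha\|_t=|\alpha_x|+|\alpha^t|.$$
Thus $\alpha=\alpha_x\cdot x+\alpha^ty$ on $\Pi_t$. We use the following terms, all relative to $t$.

* An element $\alpha$ is *positive* if $\alpha^t>|\alpha_x|$, and *strongly positive* if $\alpha^t>2|\alpha_x|$. Both conditions define convex cones.
* A basis is *good* if all its elements are positive and at least one is strongly positive.
* A *positive move* is a permutation or a replacement $\alpha_i\mapsto\alpha_i\pm\alpha_j$, between two bases all of whose elements are positive.

**Lemma 4.2.** *There is a constant $C=C(m)\ge1$ such that the following holds for every nonresonant $t$. There are good bases of arbitrarily small norm $\|\cdot\|_t$. Two good bases of norm at most $\varepsilon$ are connected by positive moves through bases of norm at most $C\varepsilon$.*

*Proof.* Write $\|\cdot\|=\|\cdot\|_t$. Constants in $O(\varepsilon)$ depend only on $m$. By Kronecker's theorem, the restriction of $\Gamma$ to $\Pi_t$ is dense in $\Pi_t^*$.

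If $b$ is strongly positive, then $b^t-|b_x|>\|b\|/3$. Given $\alpha$, let $N$ be the least integer with $N\|b\|>3\|\alpha\|$. Then
$$\alpha+Nb\text{ is positive, and }\|\alpha+Nb\|\le4\|\alpha\|+\|b\|.\tag{2}$$
By density there are arbitrarily short strongly positive elements, and we may take them primitive. Lemma 4.1(a) and (2) then give arbitrarily short good bases.

*Bases with a common strongly positive element $b$.* Suppose that two such good bases have norm $O(\varepsilon)$. By (2), every class of norm $O(\varepsilon)$ in $\Gamma/\mathbb Zb$ has a positive lift of norm $O(\varepsilon)$. Two positive lifts of one class are joined by repeatedly adding $\pm b$. By convexity, the intermediate elements are positive and of norm $O(\varepsilon)$.

If $m\ge3$, connect the induced bases of $\Gamma/\mathbb Zb$ by Lemma 4.1(c). Changes of sign can be eliminated by the sequence
$$(a,a')\to(a+a',a')\to(a+a',-a)\to(a',-a)\to(-a,a').$$
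Permutations and additions lift to positive moves, and a subtraction is the inverse of an addition. So the whole chain lifts to a chain of positive moves.

If $m=2$, there is no $x$-coordinate, and $\Gamma/\mathbb Zb$ has just two generators. Lift one of them to $a$ with $0<a^t<b^t$. This is possible because $t$ is nonresonant. The positive moves
$$(b,a)\to(b-a,a)\to(b-a,b)\to(b,b-a)$$
lead to a lift of the other generator.

*General good bases.* Choose strongly positive elements $b\neq b'$ in the two bases, and join them by Lemma 4.1(b). All elements of this sequence are strongly positive and have norm at most $\varepsilon$. By Lemma 4.1(a) and (2), each consecutive pair lies in a good basis of norm $O(\varepsilon)$. Now apply the previous case repeatedly. ∎

## 5. An immersion that is injective on the fibres of $L$

Fix $\rho>1$. For $J\subset\mathbb R$ put
$$U(J)=U_\rho(J)=\{(x,y,v):|x|\le y,\ 1\le y\le\rho,\ v/y\in J\}.$$
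On the slice $U(t)$ we have $|\alpha|\le\rho\|\alpha\|_t$, and positive elements take positive values. Set
$$\varepsilon_0=\frac{\delta}{2C\rho}.$$

Let $t$ be nonresonant. By Lemma 2.1(a),(c), a positive move between bases $A$ of norm less than $\delta/\rho$ preserves the equivalence class of $\iota\hat A$ on $Y(U(t))$. By Lemma 4.2, all good bases of norm at most $\varepsilon_0$ therefore give the same class. We call the embeddings in this class *standard*.

A standard embedding remains standard if $\rho$ is decreased or $\tau$ is increased. Indeed, a sufficiently short good basis serves for both sets of parameters.

Call an interval $[t_-,t_+]$ with nonresonant endpoints *passable* if there is a symplectic immersion $Y(U([t_-,t_+]))\to M$ that is injective on each fibre of $L$ and is standard on $Y(U(t_-))$ and on $Y(U(t_+))$.

The union of two adjacent passable intervals is passable. To see this, compose the second immersion with a symplectomorphism of $M$ so that the two germs agree along the common slice, and glue.

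**Lemma 5.1.** *For every $t_0$ there are arbitrarily small $r>0$ with the following property. Let $t_-<t_+$ be nonresonant points of $[t_0-r,t_0+r]$. If $t_0$ is resonant, assume also that $t_-\le t_0-r/4$ and $t_+\ge t_0+r/4$. Then $[t_-,t_+]$ is passable.*

*Proof.* If $t_0$ is nonresonant, take a basis $A$ that is good at $t_0$ and has norm less than $\varepsilon_0$. Both properties persist for nearby $t$, so the embedding $\iota\hat A$ works.

Now let $\xi$ generate $\Pi_{t_0}\cap\mathbb Z^m\ne0$. Since $L(\xi)\ne0$, we have $y(\xi)\ne0$. Put
$$\Lambda=\{\beta\in\Gamma:\beta(\xi)=0\},\qquad\varepsilon=\varepsilon_0/7.$$
For $\beta\in\Lambda\otimes\mathbb R$ we have $\beta_x\cdot x(\xi)+\beta^{t_0}y(\xi)=0$. In particular, $\beta$ is determined by $(\beta_x,\beta_v)$. So there are constants $c_1,c_2>0$ with
$$|\beta^{t_0}|\le c_1|\beta_x|,\qquad|\beta_x|+|\beta_v|\ge c_2\qquad(0\neq\beta\in\Lambda).\tag{3}$$

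The group $\{\beta_x:\beta\in\Lambda\}$ is dense in $\mathbb R^{m-2}$. Otherwise some nonzero $u\in\ker L$ would pair integrally with $\Lambda$, so $u\in\mathbb Z^m+\mathbb R\xi$. Since $u$ and $\xi$ lie in $\Pi_{t_0}$, this forces $u\in\mathbb R\xi$, contradicting $L(\xi)\neq0$.

By this density we can fix $\alpha_1\in\Gamma$ with
$$\alpha_1(\xi)=1,\qquad|(\alpha_1)_x|<\varepsilon.$$
Fix also a small $\mu\in(0,\varepsilon/(4m))$. We now introduce a parameter $\lambda>0$, and $o(1)$ refers to the limit $\lambda\to0$.

By Lemma 4.1(a), $\Lambda$ has a basis $\beta_2,\dots,\beta_m$ with $|(\beta_j)_x|\le\lambda$. After changing signs and order, we may assume
$$V:=(\beta_2)_v\ge(\beta_j)_v\ge0\quad\text{for all }j.$$
By (3), $V\ge c_2/2$ for small $\lambda$. Put $r=\mu/V$. Then $r\le2\mu/c_2$, which is as small as we wish. Define
$$\alpha_j=\beta_j+\beta_2\quad(j\ge3),\qquad\alpha_2=\beta_2+\sum_{j\ge3}\alpha_j .$$
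Then $A=(\alpha_1,\dots,\alpha_m)$ is a basis of $\Gamma$.

Let $\beta$ be any of $\alpha_2$, $\alpha_j$, $\alpha_2-\alpha_j$, where $j\ge3$. By construction and (3),
$$V\le\beta_v\le2mV,\qquad\beta_x=o(1),\qquad\beta^t=(t-t_0)\beta_v+o(1).$$
For small $\lambda$ this gives, uniformly in the allowed $t_\pm$:

* $\|\beta\|_t<\varepsilon$ whenever $|t-t_0|\le r$;
* $\pm\beta^{t_\pm}\ge\mu/5$, and $\pm\beta$ is strongly positive at $t_\pm$.

Choose integers $N_\pm$ such that $a_\pm=\alpha_1-N_\pm\alpha_2$ satisfies $3\varepsilon\le(a_\pm)^{t_\pm}\le4\varepsilon$. Since $|\alpha_2^{t_\pm}|\ge\mu/5$, these integers are bounded independently of $\lambda$ and $t_\pm$. So we can fix $\lambda$ small enough that $|(a_\pm)_x|<2\varepsilon$. Then $a_\pm$ is positive at $t_\pm$, with norm less than $6\varepsilon$.

Lemma 3.2 now applies to $K=A(U([t_-,t_+]))$ and $K_\pm=A(U(t_\pm))$. Let $\Phi$ be the immersion it provides, and consider $\Phi\hat A$. On a fibre of $L$, the function $\alpha_1$ varies by less than $2\rho\varepsilon<\delta$. So $\Phi\hat A$ is injective on each fibre.

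At the two ends we have $\Phi\hat A\sim\iota\hat A_\pm$, where $A_\pm=(a_\pm,\alpha_2,\dots,\alpha_m)$. The basis $A_+$ is good at $t_+$. By Lemma 2.1(b), we may replace $A_-$ by
$$SA_-=(a_--\alpha_2,\ -\alpha_2,\ \alpha_3-\alpha_2,\dots,\alpha_m-\alpha_2),$$
which is good at $t_-$. Both bases have norm less than $7\varepsilon=\varepsilon_0$. So both ends are standard. ∎

**Proposition 5.2.** *Every interval $[t',t'']$ with nonresonant endpoints is passable.*

*Proof.* For each $t\in[t',t'']$ choose a radius $r(t)$ as in Lemma 5.1. Take it so small that $(t-r(t),t+r(t))$ contains no endpoint of $[t',t'']$ other than possibly $t$ itself.

Finitely many of the intervals $(t-r(t)/3,t+r(t)/3)$ cover $[t',t'']$. By Vitali's covering lemma, some disjoint subfamily has triples that cover $[t',t'']$. Take a minimal such subfamily, with centres $c_1<\dots<c_l$, and write $r_i=r(c_i)$. Then $c_1=t'$, $c_l=t''$, and
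$$\tfrac13(r_i+r_{i+1})\le c_{i+1}-c_i<r_i+r_{i+1}.$$

Divide $[c_i,c_{i+1}]$ in the ratio $r_i:r_{i+1}$, and move the division point slightly to make it nonresonant. Its distance from $c_i$ lies in $(r_i/4,r_i)$, and its distance from $c_{i+1}$ lies in $(r_{i+1}/4,r_{i+1})$. By Lemma 5.1, these points cut $[t',t'']$ into passable intervals. ∎

## 6. Proof of Theorem C

**Step 1: one immersion.** For $j\ge1$ choose a nonresonant $t_j\in(j,j+1)$. Put
$$\tau_j=\frac1{j+2},\qquad\rho_j=2j,\qquad Y_j=Y_{\tau_j}\big(U_{\rho_j}([t_j,t_{j+1}])\big).$$
Proposition 5.2 gives an immersion of each $Y_j$. The immersions of $Y_j$ and $Y_{j+1}$ are both standard on $Y_j\cap Y_{j+1}$, so we can glue them successively.

Let $W$ be the interior of $\bigcup_jY_j$. We obtain a symplectic immersion $\Phi:W\to M$. It is injective on every fibre of $L$, because each fibre lies in a single $Y_j$.

Let $T_\sigma$ be the translation of $Y$ by $(x,y,v)=(0,\sigma,\sigma^2)$. On the translate of a fixed compact set, we have $x=O(1)$, $y=\sigma+O(1)$ and $v/y=\sigma+O(1)$ as $\sigma\to\infty$. Hence $T_\sigma$ maps any given compact subset of $Y$ into $W$ for all large $\sigma$.

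**Step 2: separating the fibres.** On $W\times\mathbb C$, with coordinate $\zeta$ on $\mathbb C$, consider the Hamiltonian $v\operatorname{Re}\zeta-y\operatorname{Im}\zeta$. With the appropriate sign convention, its time-$\ell$ flow $\chi_\ell$ fixes $u,s,\vartheta$, moves $\theta$, and sends
$$\zeta\mapsto\zeta+\ell(y+iv).$$
The flow is complete, since $W$ is $\mathbb T^m$-invariant. Put
$$F_\ell=(\Phi\times\mathrm{id})\circ\chi_\ell:W\times\mathbb C\to M\times\mathbb C.$$

We claim that $F_\ell$ is injective on any given compact set for all large $\ell$. It suffices to treat $P\times\{|\zeta|\le\varrho\}$, where $P\subset W$ is compact and $\mathbb T^m$-invariant.

Since $\Phi$ is locally injective, the pairs $q\ne q'$ in $P$ with $\Phi(q)=\Phi(q')$ form a compact set. On this set $L(q)\ne L(q')$, so $|L(q)-L(q')|\ge\eta$ for some $\eta>0$. A double point of $F_\ell$ would give such a pair with $\ell\,|L(q)-L(q')|\le2\varrho$. This is impossible once $\ell>2\varrho/\eta$, which proves the claim.

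**Step 3: the whole cylinder.** We use the exhaustion argument of [PV1], which goes back to McDuff. Open topological discs of equal area, finite or infinite, are symplectomorphic [GS]. So $Z^{2k+2}$ is symplectomorphic to the convex open set
$$Z'=(0,\infty)^m\times(0,1)^m\times(0,1)^2\times\mathbb C\subset Y\times\mathbb C .$$
Exhaust $Z'$ by compact convex sets $Z_i\subset\operatorname{int}Z_{i+1}$, and let $T_\sigma$ act trivially on $\mathbb C$.

Choose increasing $\sigma_i$ such that $T_\sigma Z_i\subset W\times\mathbb C$ for all $\sigma\ge\sigma_i$. Then choose increasing $\ell_i$ such that $F_\ell$ is injective on $\bigcup_{\sigma_i\le\sigma\le\sigma_{i+1}}T_\sigma Z_i$ for all $\ell\ge\ell_i$. Put $f_i=F_{\ell_i}T_{\sigma_i}$ on $Z_i$.

Increasing first $\sigma$ and then $\ell$ gives an isotopy of symplectic embeddings from $f_i$ to $f_{i+1}|_{Z_i}$. It is exact because $Z_i$ is convex. So there are symplectomorphisms $\psi_i$ of $M\times\mathbb C$ with $\psi_if_{i+1}=f_i$ on $Z_i$. The embeddings $\psi_1\cdots\psi_{i-1}f_i$ extend one another, and together they define a symplectic embedding $Z'\to M\times\mathbb C$. ∎

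## 7. The obstruction

**Proposition 7.1.** *Let $2\le k<n$. If $Z^{2n}$ embeds symplectically into $B^{2k}(R)\times\mathbb C^{n-k}$, then $R\ge k+1$.*

Besides standard facts about holomorphic spheres, we use two published results. Let $P$ be a closed monotone symplectic manifold, and let $A\in H_2(P)$ have $c=c_1(A)\ge2$. Fix a point $p$, a tame integrable complex structure near $p$, and a local holomorphic function $G$ with $G(p)=0$ and $dG(p)\ne0$. For tame almost complex structures $J$ that extend the fixed one, consider $J$-holomorphic spheres $f$ in class $A$ with
$$f(0)=p,\qquad\operatorname{ord}_0(G\circ f)\ge c-1.\tag{4}$$

**(I) Invariance** [MS1, Proposition 2.2.2]. For generic $J$, the simple spheres satisfying (4) form a finite set modulo reparametrizations fixing $0$. Their signed count $N(P,A)$ is independent of all choices.

**(II) Limits** [CM, Lemma 7.2]. Suppose that $J_\nu\to J$, and that $J_\nu$-spheres satisfying (4) Gromov-converge. Then the limit has distinct nonconstant components $f_1,\dots,f_l$, and points $t_i$ with $f_i(t_i)=p$, such that
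$$\sum_i\operatorname{ord}_{t_i}(G\circ f_i)\ge c-1 .$$
Infinite orders are allowed. If the marked point lies on a nonconstant component, one takes that component. Otherwise one takes the components adjacent to the tree of constant components containing it. This is an application of the argument principle, so it also holds if the functions vary, with $G_\nu\to G$.

Let $V\subset\mathbb{CP}^k$ be a smooth hypersurface of degree $k+1$. The next lemma is a version of the usual argument that rational curves through a very general point are free [Ko].

**Lemma 7.2.** *There is a point $p\in V$ with the following property. Let $G$ be an affine equation of $V$ near $p$, and let $f:\mathbb{CP}^1\to\mathbb{CP}^k$ be holomorphic of degree $e\ge1$ with $f(0)=p$. Then*
$$r:=\operatorname{ord}_0(G\circ f)\le(k+1)e-1.$$
*Moreover, the conditions $f(0)=p$ and $\operatorname{ord}_0(G\circ f)\ge r$ are cut out transversally at $f$.*

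*Proof.* The canonical bundle of $V$ is trivial, so $V$ is not uniruled, and its rational curves cover a set of measure zero.

For $e,r\ge1$, the maps of degree $e$ with contact order exactly $r$ with $V$ at $0$ form a quasi-projective variety. Split each of these varieties into finitely many smooth strata. By Sard's theorem, there is a point $p\in V$ that lies on no rational curve of $V$ and is a regular value of $f\mapsto f(0)\in V$ on every stratum. For this $p$, the order $r$ is always finite.

Let $\mathcal E\subset f^*T\mathbb{CP}^k$ be the subsheaf of sections $\xi$ with $\operatorname{ord}_0dG(\xi)\ge r$. It is a vector bundle of degree $(k+1)e-r$. In local coordinates $(G,x_2,\dots,x_k)$ at $p$ and $t$ at $0$, it has the frame $t^r\partial_G,\partial_{x_2},\dots,\partial_{x_k}$.

Tangent vectors to the stratum containing $f$ are global sections of $\mathcal E$. Since $p$ is a regular value, they include sections $\xi_2,\dots,\xi_k$ whose values in $T_pV$ are $\partial_{x_2},\dots,\partial_{x_k}$. The section $\xi_1=df(t\partial_t)$ also lies in $\mathcal E$, and its value in the fibre $\mathcal E_0$ is a nonzero multiple of $t^r\partial_G$.

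Thus global sections span $\mathcal E_0$, so $\mathcal E=\bigoplus\mathcal O(n_i)$ with all $n_i\ge0$. The nonzero global section $df(t^2\partial_t)$ vanishes in $\mathcal E_0$, so some $n_i\ge1$. Hence $(k+1)e-r\ge1$.

Finally, let $\mathcal E'\subset\mathcal E$ be the subsheaf of sections whose value in $T_p\mathbb{CP}^k$ is zero. It contains $\mathcal E(-1)$ with torsion quotient, so $H^1(\mathcal E')=0$. This is the asserted transversality. ∎

**Lemma 7.3.** *Let $P=\mathbb{CP}^k\times\mathbb{CP}^N$ carry a monotone product form, with $k\ge2$. Let $A$ be $d$ times the line class of the first factor, with $d\ge1$. Then $N(P,A)>0$.*

*Proof.* Here $c=(k+1)d$. Use the standard complex structure $J_0$, a point of $P$ lying over the point $p$ of Lemma 7.2, and the pullback of $G$. All stable $J_0$-curves of class $A$ through this point lie in one copy of $\mathbb{CP}^k$.

*Compactness.* Consider a limit as in (II), for the data $(J_0,G)$. Let $d_i$ be the degree of $f_i$. Lemma 7.2 gives
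$$c-1\le\sum_i\big((k+1)d_i-1\big)\le c-l.$$
So $l=1$ and $d_1=d$. By stability, the limit is a single sphere satisfying (4). It is simple, because a $q$-fold cover has contact order at most $c-q$.

By Lemma 7.2, all solutions for $J_0$ are regular. They count positively, since the linearized problem is complex linear. By compactness and the implicit function theorem, their number equals the count for a generic $J$ near $J_0$. It remains to find one solution.

*Existence.* Since $k\ge2$, there is a holomorphic immersion $f:\mathbb{CP}^1\to\mathbb{CP}^k$ of degree $d$ with $f(0)=p$. Its normal bundle is $\bigoplus_{i=1}^{k-1}\mathcal O(n_i)$, with $n_i\ge1$ and $\sum n_i=c-2$. Trivialize $\mathcal O(n_i)$ near $0$ so that its global sections are the polynomials in $t$ of degree at most $n_i$.

Choose a local function $G'$ that vanishes on the branch of $f$ at $0$ and whose differential along that branch is the conormal section
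$$\big(1,\ t^{n_1},\ t^{n_1+n_2},\ \dots,\ t^{n_1+\dots+n_{k-2}}\big).$$
Then $dG'$ maps the normal sections vanishing at $0$ onto the span of $t,\dots,t^{c-2}$. These sections lift to sections of $f^*T\mathbb{CP}^k$ vanishing at $0$, because $H^1(T\mathbb{CP}^1(-1))=0$. So the map
$$g\mapsto G'\circ g\bmod t^{c-1}\ \in\ t\,\mathbb C[t]/(t^{c-1}),$$
defined on maps $g$ of degree $d$ with $g(0)=p$, vanishes at $f$ and is a submersion there.

We may replace $G'$ by its Taylor polynomial of degree $c$. Among the polynomials of degree at most $c$ that vanish at $p$, consider those for which (4) has a solution of degree $d$. By the implicit function theorem, this set has nonempty interior. It is constructible by Chevalley's theorem, so it is dense. Choose a sequence $G_\nu\to G$ in it. The compactness argument above then gives a solution for $G$. ∎

*Proof of Proposition 7.1.* Fix $d\ge1$ and $0<a<a'<1$. Let $S$ be large in terms of $a$, $a'$ and $Rd$.

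The given embedding sends $\overline{D(a')}\times\overline{B^{2n-2}(S)}$ into $B^{2k}(R)\times B^{2(n-k)}(S')$ for some $S'$. Taking the product with an identity map gives, for every $N\ge n-k$, an embedding
$$\overline{D(a')}\times\overline{B^{2(k+N-1)}(S)}\hookrightarrow B^{2k}(R)\times B^{2N}(S+S').$$
For large $N$, the target lies in the monotone manifold $P=\mathbb{CP}^k\times\mathbb{CP}^N$ whose lines have areas $R$ and $R(N+1)/(k+1)$.

Choose a tame $J$ on $P$ that is standard on the embedded domain. Let $p$ be the centre of that domain, and let $G$ be its first coordinate. Approximate $J$ by generic structures. By Lemma 7.3, (I) and (II), there are nonconstant $J$-spheres $f_i$ of total area at most $Rd$, and points $t_i$, such that
$$f_i(t_i)=p,\qquad\sum_i\operatorname{ord}_{t_i}(G\circ f_i)\ge(k+1)d-1 .$$

Let $\Sigma_i$ be the component of $f_i^{-1}(D(a)\times B(S))$ that contains $t_i$. We claim that $f_i(\Sigma_i)\subset D(a)\times B(S/4)$. Otherwise, by connectedness, $D(a')\times B(S)$ would contain many disjoint balls of radius $r_0=\sqrt{a'/\pi}-\sqrt{a/\pi}$ centred on $f_i(\Sigma_i)$. Their number tends to infinity with $S$. By Lelong's inequality, each contains area at least $\pi r_0^2$ of the curve. For large $S$ this contradicts the area bound $Rd$, and the required $S$ does not depend on $N$.

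It follows that $G\circ f_i:\Sigma_i\to D(a)$ is proper. It is nonconstant, since otherwise $\Sigma_i$ would be the whole sphere and $f_i$ would be constant. Its degree is at least $\operatorname{ord}_{t_i}(G\circ f_i)$. Adding the areas gives
$$Rd\ge a\big((k+1)d-1\big).$$
Let $d\to\infty$ and $a\to1$. ∎

## 8. Proofs of Theorems A and B

*Theorem A.* Necessity is Proposition 7.1. For $k=2$, sufficiency is the main theorem of [PV2]. For $k\ge3$, take the product of the embedding in Theorem C with the identity of $\mathbb C^{n-k-1}$, and use $M\subset B^{2k}(k+1)$. ∎

*Theorem B.* Order the coordinates so that $z_0,z_1,z_2$ either all belong to one factor or belong to three different factors. The definition of $M$ then gives
$$M\subset B^{2k_1}(k_1+1)\times\dots\times B^{2k_l}(k_l+1).$$
So Theorem C proves sufficiency.

For necessity, suppose first that $k_i\ge2$. The target lies in $B^{2k_i}(R_i)\times\mathbb C^{n-k_i}$, and Proposition 7.1 gives $R_i\ge k_i+1$. If $k_i=1$, the target lies in $D(R_i)\times D(R')\times\mathbb C^{n-2}$ for some finite $R'\ge R_i$. By [HK, Theorem 1.5], such a domain contains a symplectic image of $Z^{2n}$ only if $R_i\ge2$.

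The last assertion of Theorem B is the case of $n-1\ge3$ discs. For $n=3$ it is in [PV1], and for $n=2$ it is an inclusion. ∎

Among products of balls of total dimension at least four, the only ones not settled by these theorems and [HK, PV1] are $B^4\times B^2$ and $B^4\times B^4$.
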